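\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\spin}{\mathrm{Spin}}
\newcommand{\mg}{\mathcal M_g}
\newcommand{\mgbar}{\overline{\mathcal M}_g}
\newcommand{\cy}{\mathcal Y}
\newcommand{\cx}{\mathcal X}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\dodd}{\delta_{\mathrm{odd}}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title[Kodaira Dimension of Higher Spin Moduli]{The Kodaira Dimension of the Moduli of Higher Spin Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
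\maketitle

\section*{Introduction}

This article concerns the birational type of the moduli space $\spin_{r,g}$ of $r$-spin curves, that is, of pairs $(C,L)$ with $C$ a smooth complex curve of genus $g$ and $L^{\otimes r}\cong\omega_C$. Here $r$ divides $2g-2$. The space is a finite \'etale cover of $\mg$, and it was compactified by Jarvis \cite{J1}. It is irreducible for odd $r$. For even $r$ it has an even and an odd component, according to the parity of the theta characteristic $L^{r/2}$ \cite{J2}. When $r=2$ its Kodaira dimension is known in every genus. Our main result treats all higher $r$ at once.

\begin{thmA}
If $r\ge3$ and $g\ge8$, then every component of $\spin_{r,g}$ is of general type. The Kodaira dimension of $\spin_{3,7}$ is non-negative.
\end{thmA}

There are two difficulties. The first is to find effective divisors of small slope, since for odd $r$ there is no theta-null divisor. We use the line bundle $L^{(r+1)/2}$, whose degree is only a little more than $g-1$. When it has at least two sections, an invariant of its Chow form is a modular form of slope at most $4+8/(r+1)$ along the part of the boundary divisor $\Delta_0$ where the cover is unramified. This is less than the slope $13/2$ of the canonical class for every $r\ge3$. When it has one section we use a discriminant instead.

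The second difficulty is that for $r\ge3$ the compactified space has new non-canonical singularities, so the usual extension theorems for pluricanonical forms do not apply. We avoid resolving them. We show that a modular form gives a regular pluricanonical form on a smooth model as soon as it vanishes to sufficient order along all one-parameter degenerations. These orders can be estimated from a quadratic form on the dual graph of the special fibre.

The same criterion applies to arbitrary covers of $\mg$, and gives a second result.

\begin{thmB}
There is a constant $\varepsilon>0$ such that a connected finite \'etale cover of $\mg$, $g\ge4$, is of general type whenever a non-separating Dehn twist fixes at most a proportion $\varepsilon$ of its sheets. Consequently, up to isomorphism, only finitely many components of the moduli spaces of $r$-th roots of $\omega^k$, with $g\ge 4$ and with $r$ and $k$ arbitrary, are not of general type.
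\end{thmB}

\subsection*{Previous Results}

By work of Harris, Mumford and Eisenbud \cite{HM,EH}, $\mg$ is of general type for $g\ge24$. Farkas, Jensen and Payne \cite{FJP} added $g=22,23$, and a recent preprint of Farkas \cite{F2} reaches $g=19$. Covers of these spaces are of general type too. The even component of $\spin_{2,g}$ is of general type exactly when $g\ge9$ \cite{F1,FV2}, and the odd component exactly when $g\ge12$ \cite{FV1}. To our knowledge, general type was known for $r\ge3$ only in the cases that follow from these results by passing to covers. In particular, no case with $r$ odd and $g\le18$ was known. For roots of the trivial bundle, Chiodo, Eisenbud, Farkas and Schreyer \cite{CEFS} proved general type for $3$-torsion and $g\ge12$.

Extension theorems for pluricanonical forms are due to Harris and Mumford for $\mgbar$, to Ludwig \cite{L} for $r=2$, and to Chiodo and Farkas \cite{CF} for torsion of order $3$, $4$ and $6$. Galeotti \cite{G} described the non-canonical singularities for general roots, and identified them as the main obstacle to a birational classification.

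We use several known ideas. Balancing a divisor on a cover against a Brill--Noether divisor is the strategy of \cite{F1,FV1,CEFS}. Deriving positivity from semistability goes back to Cornalba and Harris \cite{CH}, and for Chow forms to Bost and Zhang \cite{Bo,Z}. The form in Section~\ref{discr} is that of a divisor of Farkas and Verra \cite{FV1}. The form in Section~\ref{nine} comes from \cite{FMP}, in the manner of \cite{CEFS}. The dimension count behind Theorem~B is modelled on those of Tai and Borisov \cite{T,Bor} for Siegel modular varieties.

\subsection*{Overview}

The first section proves the criterion for general type. The second describes degenerations of spin structures, and the third constructs the modular forms. Theorem~A is proved in the fourth section and Theorem~B in the fifth.

\subsection*{Notation and Conventions}

We work over $\mathbb C$, with $g\ge4$. A \emph{cover} is a connected stack $\cy$, finite and \'etale over the stack $\mg$. Its Kodaira dimension is that of a smooth projective model of its coarse space. Line bundles on a base are written additively, with rational coefficients, and $\lambda$ is the determinant of the Hodge bundle. A \emph{form of weight $w$} is a non-zero section of $w\lambda$ on $\cy$. Positive rational powers of forms are allowed, with the obvious meaning after clearing denominators.

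A \emph{degeneration} is a stable curve over $B=\operatorname{Spec}\mathbb C\{z\}$ with smooth generic fibre, together with a lift of the generic point to $\cy$. A node with equation $xy=z^t$ has \emph{thickness} $t$. We write $\delta_0$ and $\delta_s$ for the total thickness of the non-separating and of the separating nodes, and $\delta=\delta_0+\delta_s$. The order $\ord F$ of a form is measured against a generator of $\lambda$ on $B$. In statements about all degenerations, we may discard those whose generic point lies in a fixed proper closed subset of $\cy$.

\section{Modular Forms and Pluricanonical Forms}

\subsection{Orders of Vanishing}

\begin{lemma}\label{local}
Let $F$ be a form, and consider a degeneration with nodes of thickness $t_1,\dots,t_l$.
\begin{enumerate}
\item We have $\ord F\ge0$.
\item We have $\ord F\ge\sum c_jt_j$, where $c_j$ is the value of $\ord F/\delta$ on a degeneration $B_j$ in which only the $j$-th node persists. The special fibre of $B_j$ may be taken general in its boundary divisor.
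\end{enumerate}
\end{lemma}

\begin{proof}
A multiple of $\lambda$ descends to the Satake compactification of $M_g$, whose boundary has codimension at least two. So a power of $F$ extends to the normalization of that compactification in the function field of $\cy$. This gives (1).

Let $q_j$ be the smoothing parameters of the nodes on a small deformation space of the special fibre. Choose $m_j$ so that the $m_j$-th power of the $j$-th Dehn twist fixes all sheets of $\cy$. After adjoining the $q_j^{1/m_j}$, the cover splits away from the boundary, and a base change of the degeneration lifts to one sheet. On that sheet $F$ is represented by $h\prod q_j^{c_j}$, where $h$ is holomorphic and vanishes on no boundary divisor. Take for $B_j$ a disc transversal to the $j$-th boundary divisor at a general point.
\end{proof}

Suppose that $\cy$ carries a theta characteristic, and hence a quadratic form on the homology of the fibres with $\mathbb Z/2$ coefficients. We call a side of a separating node \emph{even} or \emph{odd} according to the Arf invariant of the corresponding summand. This is unchanged on passing to $B_j$, where it is the parity of the limit theta characteristic on that side.

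\subsection{Automorphisms of Stable Curves}

Let $\sigma$ be an automorphism of a stable curve $C$. Write its eigenvalues on $H^0(C,\omega^2)$ as $e^{2\pi i\alpha_k}$ with $0\le\alpha_k<1$, and put $\age\sigma=\sum\alpha_k$. This is the age on the \emph{logarithmic} cotangent space of $\mgbar$.

For smooth curves we quote \cite[\S1]{HM}: in genus at least two, a non-trivial automorphism of age less than one is a hyperelliptic involution in genus two or three, or a bielliptic involution in genus two. For singular curves we need a logarithmic version of their analysis.

\begin{lemma}\label{aut}
Let $C$ have genus $g\ge4$, and let $\sigma$ have order $n>1$ and $\age\sigma<1$. Then $C$ is singular, and one of the following holds.
\begin{enumerate}
\item $\age\sigma\ge1-1/n$.
\item $n=2$, and $C$ has a separating node.
\item $\age\sigma\ge1/2$, and $\sigma$ acts with order $4$ on a smooth elliptic tail and with order dividing $4$ on the smoothing parameter of its node.
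\item $\age\sigma\ge1/3$, and $\sigma$ acts with order $3$ or $6$ on a smooth elliptic tail and with order dividing $6$ on the smoothing parameter of its node.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_i$ be the normalized components, and let $P_i\subset C_i$ be the branches of the nodes. Quadratic residues give an equivariant exact sequence
\[
0\to\bigoplus_i H^0(C_i,\omega_{C_i}^2(P_i))\to H^0(C,\omega^2)\to\mathbb C^{\text{nodes}}\to0 .
\]
A cycle of $m$ summands of dimension $d$ contributes at least $d(m-1)/2$ to the age. So $\sigma$ either fixes all nodes, or exchanges exactly two at a cost of $1/2$. In particular, an orbit of branches has length $1$, $2$ or $4$, and length $4$ requires that two nodes be exchanged.

\emph{Components that move.} Let $C_1$ lie in an orbit of length $m\ge2$. A fixed node on $C_1$ forces $m=2$ and joins $C_1$ to $\sigma C_1$. If $m\ge3$, then $d=0$, so the orbit consists of three-pointed lines. It then carries at least nine branches of moving nodes, which is impossible. Thus $m=2$ and $d\le1$.

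If no node moved, then $C=C_1\cup\sigma C_1$ would have genus at most three. So two nodes move, and $C_1$ is a three-pointed line. If $\sigma^2$ were non-trivial on $C_1$, it would exchange the branches of a self-node. That node and its image would be the two moving nodes, and $C$ would have genus two. Hence $\sigma^2$ is trivial on every component that moves.

\emph{Components on which $\sigma$ has order $m\ge3$.} Such a component $C_i$ has genus at most one, by \cite{HM}. In genus zero, $P_i$ contains a free orbit. So $m=4$, two nodes move, and in a suitable coordinate $dx^2/(x^4-1)$ is an eigenvector with eigenvalue $-1$. The age would be at least one.

In genus one, let $\zeta$ be the eigenvalue on $H^0(\omega_{C_i})$. By the residue sequence, the eigenvalues on $H^0(\omega_{C_i}^2(P_i))$ are $\zeta^2$ and the $\zeta\chi$. Here $\chi$ runs through the eigenvalues on $\mathbb C^{P_i}$, with one copy of $1$ omitted. A translation would give an orbit of length four, and so age at least one. Thus $\zeta$ has order $m\in\{3,4,6\}$.

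Suppose that a point of $P_i$ moves. Then $m$ is even and $-\zeta$ occurs. For $m=6$ this is inverse to $\zeta^2$, giving age at least one. For $m=4$ we have $\zeta^2=-1$, so no node moves, and the orbit forms a self-node. As $g>2$ there is a second orbit. So both $\zeta$ and $\zeta^{-1}=-\zeta$ occur, which is again impossible.

Therefore $P_i$ is fixed pointwise. If $|P_i|=1$, then $C_i$ is an elliptic tail, contributing $1/2$ if $m=4$ and at least $1/3$ otherwise. If $|P_i|\ge2$, then $\zeta$ and $\zeta^2$ both occur, so $m=4$ and the contribution is at least $3/4$.

\emph{Conclusion.} In the last case $\sigma^2$ is trivial on all other components, so $n=4$ and (1) holds. If instead there is a tail with $m\ge3$, then $\sigma^2$ is trivial on the adjacent component, and (3) or (4) holds.

Otherwise $n=2$, and (1) holds unless the age is zero. In that event $\sigma$ fixes all nodes and components. On some $C_i$ it is an involution that acts trivially on the deformations of $(C_i,P_i)$, where $P_i$ is unordered. The types with such an involution are $(2,0)$, $(1,2)$, $(0,4)$, $(1,1)$ and $(0,3)$, and exchanged points form self-nodes. The first three types give $g=2$. The last two give a separating node.
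\end{proof}

\subsection{A Criterion for General Type}

\begin{theorem}\label{crit}
Let $F$ be a form of weight $w$ on a cover $\cy$. Suppose that every degeneration with $\delta>0$ satisfies
\begin{itemize}
\item[(a)] $\ord F\ge\delta+1$,
\item[(b)] $\ord F\ge\delta+2\delta_s$, and
\item[(c)] $\ord F\ge\delta+4t$ if the special fibre has a smooth elliptic tail attached at a node of thickness $t$.
\end{itemize}
Then $\cy$ has non-negative Kodaira dimension if $w=13$, and is of general type if $w<13$. If $\cy$ carries a theta characteristic, then {\rm(c)} is needed only for odd tails.
\end{theorem}

\begin{proof}
First let $w=13$. Let $Y$ be a smooth projective model with a morphism to $\overline M_g$. On $\mgbar$ the logarithmic canonical bundle is $13\lambda$ minus the boundary \cite{HM}. So $F$ defines a pluricanonical form $\Phi$ on a dense open subset of $Y$. Over the deformation space of a stable curve,
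\[
\Phi=f\,\theta\big/\textstyle\prod_j q_j ,
\]
where $f$ represents $F$ and $\theta$ generates the logarithmic canonical bundle. We show that $\Phi$ has no pole along any prime divisor $E\subset Y$.

Take coordinates $z_1,\dots,z_{3g-3}$ at a general point of $E=\{z_1=0\}$, and let $C$ be the stable curve at that point. Off $E$, a small neighbourhood parametrizes smooth curves without automorphisms. The loop around $E$ therefore determines an automorphism $\sigma$ of $C$, of order $n$ say. After the substitution $z_1=z^n$, the map to $\overline M_g$ lifts equivariantly to the deformation space of $C$. The $z$-axis is a degeneration.

The logarithmic cotangent space at $C$ is $H^0(C,\omega^2)$. So we may take $\theta=\bigwedge\theta_k$, where $\theta_k$ is a logarithmic $1$-form with eigenvalue $e^{2\pi i\alpha_k}$. The frame $dz_1/z_1,dz_2,\dots,dz_{3g-3}$ is invariant, so the coefficients of $\theta_k$ in this frame are divisible by $z^{n\alpha_k}$. Hence $\Phi$ is regular along $E$ provided that
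\begin{equation}\label{need}
\ord F-\delta+n\age\sigma\ \ge\ n .
\end{equation}

This is clear if $\age\sigma\ge1$. If $C$ is smooth and $\age\sigma<1$, then $\sigma=1$, and $\Phi$ is the pullback of a regular form. Suppose that $C$ is singular. If $\sigma=1$, or in case (1) of Lemma~\ref{aut}, then \eqref{need} follows from (a). In case (2) it follows from (b).

In the other two cases, $\sigma$ acts on the smoothing parameter of the tail by $e^{2\pi it/n}$. In case (3) this gives $t\ge n/4$, and (b) suffices. In case (4) it gives $t\ge n/6$, and (c) suffices. In case (4), moreover, the monodromy around $E$ permutes transitively the three non-zero classes in the mod $2$ homology of the tail. An invariant quadratic form is constant on these classes, so the tail is odd.

If $w<13$, apply the above to $F\cdot G^{1/m}$ for all non-zero sections $G$ of $m(13-w)\lambda$ on $\mgbar$. Since $\lambda$ is big, the plurigenera of $Y$ grow like $m^{3g-3}$.
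\end{proof}

Since $\frac43\delta\ge\delta+1$ for $\delta\ge3$, we have the following test.

\begin{corollary}\label{test}
Conditions {\rm(a)--(c)} hold if $\ord F\ge\frac43\delta_0+5\delta_s$ on all degenerations, and $\ord F\ge\delta+1$ on those with $\delta_s=0$ and $\delta\in\{1,2\}$.
\end{corollary}

\subsection{Forms on $\mg$}\label{levelone}

For each $g$ there is a form $P$ on $\mg$, of weight $s=s(g)$, with
\begin{equation}\label{P}
\ord P\ge\delta_0+(12-s)\delta_s .
\end{equation}
It is obtained from one of three effective divisors on $\mgbar$.
\begin{itemize}
\item If $g+1$ is composite, take a Brill--Noether divisor \cite[Theorem~1]{EH}. Its class is proportional to $(g+3)\lambda-\frac{g+1}6\delta_0-\sum_{i\ge1} i(g-i)\delta_i$, so $s=6+12/(g+1)$.
\item If $g=10$, take the $K3$ divisor \cite{FP}. Its class is $7\lambda-\delta_0-\sum_{i\ge1} b_i\delta_i$ with all $b_i\ge5$, so $s=7$.
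\item Otherwise $g=2d-2$ is even, and we take the Petri divisor \cite[Theorem~2]{EH}. Its class is proportional to $(6d^2+d-6)\lambda-d(d-1)\delta_0-\sum_{i\ge1} b_i\delta_i$ with $b_i\ge b_1=(2d-3)(3d-2)$.
\end{itemize}
Thus $s\le17/2$ for all $g\ge4$. For $g=7,8,9$ the values are $15/2$, $22/3$, $36/5$. For $g\ge10$ we have $s\le7$, except that $s(12)=295/42$.

\section{Degenerations of Spin Structures}

\subsection{Energy}

Consider a degeneration of $r$-spin curves, and let $f:\cx\to B$ be its minimal regular model. The dual graph $\Gamma$ of the special fibre has $\delta$ edges, of which $\delta_s$ are separating. We identify vertical $\mathbb Q$-divisors with functions on the vertices of $\Gamma$.

The fraction field of $\mathbb C\{z\}$ has trivial Brauer group, so $L$ exists as a line bundle on the generic fibre. Let $N=L^a$ and $x=a/r$. An extension $\cn$ of $N$ to $\cx$ satisfies
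\[
\cn^r\cong\omega^a(rV)
\]
for a function $V$ with values in $\frac1r\mathbb Z$, unique up to a constant. Changing the extension adds an arbitrary integer-valued function to $V$.

\begin{defn}
The \emph{energy} of $\cn$ is
\[
\en(\cn)=-V^2=\sum_{\text{edges }vv'}(V(v)-V(v'))^2 ,
\]
and $e(N)$ is the least energy of an extension of $N$. The \emph{twist} of $N$ at an edge $vv'$ is the distance $y\in[0,\frac12]$ from $V(v)-V(v')$ to $\mathbb Z$.
\end{defn}

\begin{lemma}\label{energy}
We have $e(N)\le\sum_{\mathrm{edges}}y(1-y)$. If $\delta_s=0$ and $\delta\le2$, then either $\Gamma$ has one vertex and $e(N)=0$, or $\Gamma$ consists of two vertices joined by two edges and $e(N)=2y^2$.
\end{lemma}

\begin{proof}
Replace $V$ by $V-\lfloor V+u\rfloor$, with $u$ uniformly distributed in $[0,1]$. Across an edge of twist $y$, the difference has absolute value $y$ with probability $1-y$, and $1-y$ with probability $y$. Its mean square is $y(1-y)$. The second statement is immediate.
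\end{proof}

\subsection{Riemann--Roch}

We use the Deligne pairing $\langle\ ,\ \rangle$ for families of nodal curves, together with the isomorphisms
\[
2\det Rf_*\cn=2\lambda+\langle\cn,\cn\rangle-\langle\cn,\omega\rangle,\qquad
\kappa:=\langle\omega,\omega\rangle=12\lambda-\delta ,
\]
which commute with base change (\cite{D}, \cite[Ch.~XIII]{ACG}). On $\spin_{r,g}$ they identify $\langle N,N\rangle$, $\langle N,\omega\rangle$ and $\det Rf_*N$ with rational multiples of $\lambda$. On a degeneration, bilinearity shows that these identifications extend to
\begin{gather}
\langle\cn,\cn\rangle=x^2\kappa+2x\,V\!\cdot\omega-\en(\cn),\qquad
\langle\cn,\omega\rangle=x\kappa+V\!\cdot\omega,\label{pair}\\
\det Rf_*\cn=\lambda-\tfrac12x(1-x)\kappa+(x-\tfrac12)V\!\cdot\omega-\tfrac12\en(\cn).\label{rr}
\end{gather}
Here a number stands for that multiple of the closed point of $B$. Thus a regular section of $w\lambda-c$ has order at least $c$ as a section of $w\lambda$.

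Let $\tau(\cn)$ be the length of the torsion of $R^1f_*\cn$. The extension adapted to the sections of $N$ may have large energy, but the next lemma shows that $\tau$ makes up for this.

\begin{lemma}\label{fixed}
Suppose that $x>\frac12$ and that $H^1(N)=0$ on the generic fibre. Then $N$ has an extension $\cn$ whose linear system has no vertical fixed component, with $\en(\cn)-2\tau(\cn)\le e(N)$.
\end{lemma}

\begin{proof}
Let $\cn'$ have least energy, let $\varphi\ge0$ be the vertical fixed part of its linear system, and put $\cn=\cn'(-\varphi)$. Then $f_*\cn=f_*\cn'$. As $\det f_*=\det Rf_*+\tau$, formula \eqref{rr} gives
\[
\en(\cn)-2\tau(\cn)=e(N)-2\tau(\cn')-(2x-1)\,\varphi\cdot\omega .
\]
Finally, $\omega$ has non-negative degree on every component.
\end{proof}

\subsection{The General Spin Curve}

\begin{lemma}\label{general}
Let $r\ge3$, let $j>0$ be prime to $r$, and let $L$ be an $r$-spin structure on a very general curve $C$. Every divisor $D$ with $\co(D)\cong L^j$, effective or not, has at least $g$ points in its support.
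\end{lemma}

\begin{proof}
Let $n$ be the number of points. The divisor $rD$ is that of a meromorphic $j$-differential. By \cite[Theorem~1.1]{BCGGM}, a component of a projectivized stratum of $j$-differentials with $n$ zeros and poles has dimension $2g-3+n$, unless it consists of $j$-th powers of holomorphic $1$-forms, in which case it has dimension $2g-2+n$. The component at hand dominates $\mg$.

In the first case this gives $n\ge g$. In the second case, every zero of the $1$-form has order divisible by $r$. So $n\le(2g-2)/r<g-1$, and the dimension is too small.
\end{proof}

\section{Construction of the Forms}

Each form below is first defined on a dense open subset. The estimates for degenerations with $\delta=0$ then show that it is regular on the whole cover.

\subsection{Odd $r$}

Let $r\ge3$ be odd. Put $\rho=(r-1)/(r+1)$ and
\[
w_{r,g}=4+\frac8{r+1}\quad\text{if }g>r+1,\qquad
w_{r,g}=4+\frac{12r+8}{(r+1)^2}\quad\text{if }g=r+1 .
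\]

\begin{proposition}\label{W}
There is a form $W$ of weight $w_{r,g}$ on $\spin_{r,g}$ with
\[
\ord W\ge\delta-\frac{4r^2}{(r+1)^2}\,e(L^{(r+1)/2}).
\]
In particular $\ord W\ge(1-\rho)\delta$. If $\delta_s=0$, then $\ord W\ge1$ for $\delta=1$, and $\ord W\ge2-2\rho^2$ for $\delta=2$.
\end{proposition}

\begin{proof}
All twists are at most $(r-1)/2r$, so the last assertions follow from the first and Lemma~\ref{energy}. Put
\[
N=L^{(r+1)/2},\qquad x=\frac{r+1}{2r},\qquad k=\frac{g-1}r,\qquad A=\frac{(r+1)^2}{4r}.
\]
Then $N$ has degree $d=g-1+k=(r+1)k$, and $\omega\otimes N^{-1}=L^{(r-1)/2}$ has degree $g-1-k$. By Lemma~\ref{general}, on a general spin curve $H^1(N)=0$, so $h^0(N)=k$. If $k\ge2$, the lemma also gives $H^1(N(-p))=0$ for all $p$, so $N$ has no base points. If $k=1$, it shows that the divisor in $|N|$ is reduced. Given a degeneration, let $\cn$ be the extension in Lemma~\ref{fixed}.

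\emph{The case $k\ge2$.} The pairing $(\xi,\xi')\mapsto\langle \xi,\xi'\rangle$ is a polynomial of bidegree $(d,d)$ on $H^0(N)\times H^0(N)$ with values in $\langle N,N\rangle$. It is the Chow form of the image cycle of $C$ in $\mathbb P^{k-1}$.

We claim that this Chow form is semistable for general $C$. For $k=2$ it is a power of the determinant. For $k>2$, consider a projection to $\mathbb P^i$ with $1\le i\le k-2$. By the Brill--Noether theorem, the degree $d'$ of the image cycle satisfies
\[
\frac{d'}i\ge1+\frac g{i+1}\ge1+\frac g{k-1}=\frac d{k-1}.
\]
So the image curve is linearly semistable, and hence Chow semistable by \cite[Theorem~4.12]{M}. The same then holds for any multiple of it.

Choose a homogeneous $\mathrm{SL}_k$-invariant of positive degree that does not vanish at the general Chow form. After extracting a root, it gives a non-zero section of $\langle N,N\rangle-(2d/k)\det f_*N$.

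On a degeneration, let $\xi,\xi'$ be general $\mathbb C$-linear combinations of a basis of $f_*\cn$. Their divisors have no common component, so the order of $\langle \xi,\xi'\rangle$ is their intersection number, which is non-negative. The coefficients of the Chow form are therefore regular on $B$. By \eqref{pair} and \eqref{rr}, our section extends to a regular section of
\begin{equation}\label{chow}
\langle\cn,\cn\rangle-2(r+1)\det f_*\cn
=A\kappa-2(r+1)\lambda+r\en(\cn)-2(r+1)\tau(\cn).
\end{equation}
The terms in $V\!\cdot\omega$ have cancelled. So the section has weight $12A-2(r+1)$, and by Lemma~\ref{fixed} it has order at least $A\delta-r\,e(N)$. Let $W$ be its $(1/A)$-th power.

\emph{The case $k=1$.} Let $\xi$ generate $f_*\cn$. Its divisor $D$ is horizontal, and $d\xi$ gives a section of $(\cn\otimes\omega)|_D$. The norm of this section to $B$ is the \emph{discriminant} of $\xi$. It is a regular section of $\langle\cn,\cn\otimes\omega\rangle$, and it is non-zero because $D$ is generically reduced. It is homogeneous in $\xi$ of degree $2d+2g-2=4r+2$. So it defines a canonical regular section of
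\[
\langle\cn,\cn\otimes\omega\rangle-(4r+2)\det f_*\cn
=2A\kappa-(4r+2)\lambda+2r\en(\cn)-(4r+2)\tau(\cn).
\]
This has weight $24A-(4r+2)$ and order at least $2A\delta-2r\,e(N)$. Let $W$ be its $(1/2A)$-th power.
\end{proof}

\subsection{The Discriminant of an Odd Theta Characteristic}\label{discr}

Now let $r=4$. The bundles $L$ and $L^3$ have the same twists, which are $0$, $\frac14$ or $\frac12$. Let $\dodd$ be the number of edges of twist $\frac14$. These are the edges at which $L^2$ has non-zero twist.

Parts (1) and (3) below recover the boundary coefficients of the divisor of Farkas and Verra \cite{FV1}. We need the additional vanishing in (2), so we give the argument.

\begin{proposition}\label{Z}
On the odd component of $\spin_{4,g}$ there is a form $Z$ of weight $g+8$ with the following properties.
\begin{enumerate}
\item $\ord Z\ge\frac{g+2}4\delta-\frac{g-2}4\dodd$.
\item If $\delta=\delta_0=\dodd=2$, then $\ord Z\ge4$.
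\item If the special fibre is a general curve with one separating node, whose even side has genus $i$, then $\ord Z\ge2i\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a general curve the odd theta characteristic $N=L^2$ has one section $\xi$, with reduced divisor \cite{FV1}. Let $D\subset\cx$ be the closure of this divisor, and put $\cn=\co(D)$. Write $\omega=\co(2D+\varphi)$, where $\varphi$ is vertical with minimum value zero. Then $V=-\varphi/2$.

Both $f_*\cn$ and $f_*(\omega\otimes\cn^{-1})=f_*\co(D+\varphi)$ are generated by $\xi$. Duality and \eqref{rr} therefore give
\begin{equation}\label{dual}
2\det f_*\cn=\lambda-\tfrac18\kappa-\tfrac12\en(\cn)+\tau(\cn).
\end{equation}
The same holds for $\cn'=\co(D+\lfloor\varphi/2\rfloor)$, with the same left side. Since $\en(\cn')=\dodd/4$, we get $\en(\cn)-2\tau(\cn)\le\dodd/4$.

Let $Z$ be the discriminant of $\xi$. By \eqref{pair} and \eqref{dual}, it is a regular section of
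\begin{multline*}
\langle\cn,\cn\otimes\omega\rangle-(4g-4)\det f_*\cn\\
=\tfrac{g+2}4\kappa-(2g-2)\lambda-\varphi\cdot\omega+(g-2)\en(\cn)-(2g-2)\tau(\cn).
\end{multline*}
So $Z$ has weight $g+8$, and
\[
\ord Z\ge\tfrac{g+2}4\delta-\tfrac{g-2}4\dodd+\varphi\cdot\omega .
\]
This proves (1).

In case (2), the special fibre of $\cx$ has two components, and $\varphi\ne0$. An extension of $L$ has integral degree on each component. With two parallel edges of twist $\frac14$, this forces $\deg\omega\equiv2\pmod4$ on each component. So $\varphi\cdot\omega\ge2$.

In case (3), let $C_1$ be the even side and $p$ its point of attachment. The restriction of $\co(D)$ to $C_1$ is effective. It has the form $\eta(jp)$, where $\eta$ is an even theta characteristic, and $\eta$ has no sections because $C_1$ is general. So $D\cdot C_1\ge i$, whence $\varphi\cdot C_1\le-1$. Also $\varphi\cdot R=-2D\cdot R\le0$ for each curve $R$ of the rational chain. Thus $\varphi$ drops by at least one at every step along the chain from $C_1$. Its value on $C_1$ is at least $\delta$, and so $\varphi\cdot\omega\ge(2i-1)\delta$.
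\end{proof}

\subsection{A Form in Genus Nine}\label{nine}

\begin{proposition}\label{X}
On each component of $\spin_{4,9}$ there is a form $X$ of weight $85/2$ such that $\ord X\ge\frac{55}8\delta-14\,e(L^3)$ whenever $\delta_s=0$.
\end{proposition}

\begin{proof}
Let $\mathbb E=f_*\omega$, and let $\mathcal K$ be the kernel of $f^*\mathbb E\to\omega$. This map is surjective when $\delta_s=0$. Put $N=L^3$. By \cite{FMP}, on a non-hyperelliptic curve of genus nine, the bundle $\bigwedge^2\mathcal K\otimes\omega\otimes L^{-1}$ has a section exactly when $L\cong\co(D-D')$, with $D$ and $D'$ effective of degrees $6$ and $2$. Lemma~\ref{general} excludes this on a general spin curve.

The bundle $\bigwedge^2\mathcal K\otimes N$ has Euler characteristic zero. The inverse of its determinant of cohomology therefore has a canonical section $X$, and we have just seen that $X\ne0$. On a degeneration with $\delta_s=0$, this section is regular for every extension $\cn$.

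Now use the Koszul sequence
\[
0\to\textstyle\bigwedge^2\mathcal K\to\bigwedge^2f^*\mathbb E\to f^*\mathbb E\otimes\omega\to\omega^2\to0 .
\]
Since $\chi(N)=4$ and $\chi(N\otimes\omega)=20$, we get
\begin{multline*}
\det Rf_*(\textstyle\bigwedge^2\mathcal K\otimes\cn)\\
=36\det Rf_*\cn-9\det Rf_*(\cn\otimes\omega)+\det Rf_*(\cn\otimes\omega^2)+(32-20)\lambda .
\end{multline*}
By \eqref{rr} with $x=\frac34,\frac74,\frac{11}4$, this equals $40\lambda-\frac{55}8\kappa-14\en(\cn)$. Take $\cn$ of least energy.
\end{proof}

\section{The Kodaira Dimension of $\spin_{r,g}$}

\subsection{Odd Primes}

\begin{proposition}\label{odd}
If $r$ is an odd prime and $g\ge8$, then $\spin_{r,g}$ is of general type.
\end{proposition}

\begin{proof}
Let $F=W^\beta P^{2-\beta}$. By Proposition~\ref{W} and \eqref{P}, the hypotheses of Corollary~\ref{test} hold if
\begin{equation}\label{beta}
\beta\rho\le\tfrac23,\qquad2\beta\rho^2\le1,\qquad\beta(1-\rho)+(2-\beta)(12-s)\ge5 .
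\end{equation}
The weight of $F$ is $\beta w_{r,g}+(2-\beta)s$. Since $r$ divides $g-1$, the following table covers all cases.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c}
r&g&w_{r,g}\le&s\le&\beta&\text{weight of }F\le\\ \hline
3&\ge10&6&7&10/9&116/9\\
7&8&87/16&22/3&8/9&701/54\\
5,7,11&\ge11&16/3&295/42&2/3&814/63\\
\ge13&\ge14&237/49&7&1/2&633/49
\end{array}
\]
In each row \eqref{beta} holds and the weight is less than $13$. Now apply Theorem~\ref{crit}.
\end{proof}

\subsection{Four-Spin Curves}

\begin{proposition}\label{four}
The odd components of $\spin_{4,11}$ and $\spin_{4,9}$ are of general type.
\end{proposition}

\begin{proof}
For $g=11$ take $F=Z^{2/7}P^{15/14}$, of weight $181/14<13$. Then
\[
\ord F\ge2\delta-\tfrac9{14}\dodd+\tfrac{30}7\delta_s\ge\tfrac43\delta_0+5\delta_s .
\]
Suppose that $\delta_s=0$ and $\delta\in\{1,2\}$. If $\dodd=0$, then $\ord F\ge2\delta$. Otherwise $\dodd=2$, and Proposition~\ref{Z}(2) gives $\ord F\ge\frac87+\frac{15}7>3$. So Corollary~\ref{test} applies.

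For $g=9$ take $F=X^{1/7}Z^{1/6}P^{47/84}$, of weight $194/15<13$. If $\delta_s=0$, then
\[
\ord F\ge2\delta-2e(L^3)-\tfrac7{24}\dodd .
\]
By Lemma~\ref{energy}, an edge of twist $\frac14$ lowers the bound $2\delta$ by at most $\frac38+\frac7{24}=\frac23$, and an edge of twist $\frac12$ lowers it by at most $\frac12$. So $\ord F\ge\frac43\delta$. If $\Gamma$ has one vertex, then $\ord F\ge2\delta$. If $\Gamma$ has two vertices and two edges, the total loss is $0$, $\frac56$ or $1$, according as the twist is $0$, $\frac14$ or $\frac12$. So $\ord F\ge3$ in this case. This proves (a) of Theorem~\ref{crit} when $\delta_s=0$.

Next take a general degeneration with one separating node, whose even side has genus $i$. Lemma~\ref{local}(1) gives $\ord X\ge0$. With Proposition~\ref{Z}(3) and \eqref{P} we find
\[
\ord F\ge\Bigl(\frac i3+\frac{94}{35}\Bigr)\delta .
\]
This exceeds $3\delta$. For an odd elliptic tail we have $i=8$, and it exceeds $5\delta$.

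Lemma~\ref{local}(2) now gives $\ord F\ge\frac43\delta_0+3\delta_s$ on all degenerations, with an additional $2t$ if there is an odd elliptic tail of thickness $t$. This proves (b), the rest of (a), and (c) for odd tails.
\end{proof}

\subsection{The Main Theorem}

If $r'$ divides $r$, then $L\mapsto L^{r/r'}$ makes each component of $\spin_{r,g}$ a finite cover of a component of $\spin_{r',g}$. An integer $r\ge3$ is divisible by an odd prime or by $4$. The first case is settled by Proposition~\ref{odd}.

In the second case $g$ is odd, so $g\ge8$ means $g\ge9$. The even component of $\spin_{2,g}$ is then of general type \cite{F1}, and so is the odd component if $g\ge13$ \cite{FV1}. The two cases left are those of Proposition~\ref{four}. This proves the first part of Theorem~A.

\begin{theorem}
For $r\ge3$ and $g\ge8$, every component of $\spin_{r,g}$ is of general type.
\end{theorem}

In genus seven the method gives weight exactly $13$.

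\begin{proposition}
The Kodaira dimension of $\spin_{3,7}$ is non-negative.
\end{proposition}

\begin{proof}
The form $F=W^{4/3}P^{2/3}$ has weight $13$, and $\beta=4/3$ satisfies the first two inequalities of \eqref{beta}. By Lemma~\ref{local}(2) and Corollary~\ref{test}, it remains to show that $\ord F\ge5\delta$ when there is a single node and it is separating. Separating twists act trivially on spin structures, so we may assume that $\delta=1$.

If both sides have genus at least two, the Brill--Noether class shows that $P^{2/3}$ already has order at least $5$. If there is an elliptic tail, then $P^{2/3}$ has order at least $3$. In this case extend $N=L^2$ with degree $1$ on the tail and degree $7$ on the other component. This extension $\cn$ has energy $1/9$.

The bundle $\cn$ has positive degree on both components, and all its sections have a common zero on the tail. So the intersection number of the divisors of two general sections is positive, whether or not they contain a vertical component. The Chow form is therefore divisible by $z$. As $A=4/3$, formula \eqref{chow} gives $\ord W^{4/3}\ge\frac43-\frac13+1=2$.
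\end{proof}

\section{Other Covers}

\subsection{Covers with Few Unramified Sheets}

\begin{theorem}\label{few}
There is an $\varepsilon>0$ such that every cover of $\mg$, $g\ge4$, in which a non-separating Dehn twist fixes at most a proportion $\varepsilon$ of the sheets, is of general type.
\end{theorem}

\begin{proof}
By \cite{HM,EH} we may fix $g\le23$. Let $\cy$ have $\nu$ sheets, of which $\nu_0$ are fixed. Let $\overline\cy$ be the normalization of $\mgbar$ in $\cy$. The class $\kappa$ is ample \cite{CH}. So for sufficiently divisible $m$,
\[
h^0(\overline\cy,m\kappa)\sim c_1\nu\,m^{3g-3},
\]
where $c_1>0$ depends only on $g$.

Pull $\overline\cy$ back along the gluing map $\overline{\mathcal M}_{g-1,2}\to\mgbar$. Let $\mathcal E$ be the normalization of the union of those components along which $\overline\cy\to\mgbar$ is generically \'etale. It has degree $\nu_0$ over $\overline{\mathcal M}_{g-1,2}$. The conormal bundle of the gluing map is $\psi=\psi_1+\psi_2$.

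If a section of $m\kappa$ vanishes to order $i$ along these components, then its term of order $i$ is a section of $m\kappa+i\psi$ on $\mathcal E$. This section is regular, by the local factorization in the proof of Lemma~\ref{local}. Fix an ample $H$ on $\overline{\mathcal M}_{g-1,2}$ such that $H$ and $H-\psi$ both have non-zero sections. Vanishing to order $24m$ then imposes at most
\[
\sum_{i<24m}h^0(\mathcal E,m\kappa+i\psi)\le24m\,h^0\bigl(\mathcal E,m(\kappa+24H)\bigr)=(c_2\nu_0+o(1))\,m^{3g-3}
\]
conditions, where $c_2$ depends only on $g$.

Suppose that $\nu_0/\nu<c_1/c_2$. Then some non-zero section satisfies all these conditions. Its $m$-th root is a form $G$ of weight $12$. A degeneration with $\delta=\delta_0=1$ lies on a fixed sheet, so on it $\ord G\ge1+24$.

Put $F=P^{3/2}G^{1/50}$. Since $s\le17/2$, its weight is at most $\frac{51}4+\frac6{25}<13$, and $\ord F\ge\frac32\delta_0+\frac{21}4\delta_s$. In particular $\ord F\ge3$ when $\delta=2$. When $\delta=\delta_0=1$ we have $\ord F\ge\frac32+\frac12=2$. So Corollary~\ref{test} applies.
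\end{proof}

\subsection{Roots of Powers of the Canonical Bundle}

Let $\mathcal R_{g,\ell}$ be the moduli space of curves with a line bundle of order exactly $\ell$. The following corollary completes the proof of Theorem~B.

\begin{corollary}
If $g\ge4$ and $\ell\ge1/\varepsilon$, then $\mathcal R_{g,\ell}$ is of general type. Up to isomorphism, only finitely many components of the moduli spaces of $r$-th roots of $\omega^k$ with $g\ge4$ are not of general type.
\end{corollary}

\begin{proof}
The sheets of $\mathcal R_{g,\ell}$ are the vectors of order $\ell$ in $(\mathbb Z/\ell)^{2g}$. In suitable coordinates, a non-separating twist fixes those with first coordinate zero. Varying that coordinate gives $\ell$ sheets for each fixed one. So the proportion of fixed sheets is at most $1/\ell$, and Theorem~\ref{few} applies.

Now take a component of a space of roots $L$ that is not of general type, so that $g\le23$. Let $n>0$ be least with $L^n\cong\omega^j$ for some $j$. After twisting $L$ by a power of $\omega$, we may assume that $0\le j<n$. Put $\ell=\gcd(n,j)$. Comparing degrees shows that $n/\ell$ divides $2g-2$. The bundle $L^{n/\ell}\otimes\omega^{-j/\ell}$ has order exactly $\ell$, so the component covers $\mathcal R_{g,\ell}$. Hence $\ell<1/\varepsilon$ and $n<44/\varepsilon$, which leaves finitely many possibilities.
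\end{proof}

\section*{Conclusion}

For every $r\ge3$ the moduli of $r$-spin curves is of general type from genus eight on, well inside the range where $\mg$ is unirational. We do not know whether eight is the best possible bound. In the case $\spin_{3,7}$ our forms give weight exactly $13$. The same happens for even theta characteristics in genus eight, where the Kodaira dimension is zero \cite{FV2}. If $\spin_{3,7}$ also has Kodaira dimension zero, then the bound in Theorem~A is sharp.

\begin{thebibliography}{99}

\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of Algebraic Curves II}, Springer, 2011.

\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. 6 (2019).

\bibitem{Bor} L. Borisov, \emph{A finiteness theorem for subgroups of $\mathrm{Sp}(4,\mathbb Z)$}, J. Math. Sci. 94 (1999).

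\bibitem{Bo} J.-B. Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. 118 (1994).

\bibitem{CEFS} A. Chiodo, D. Eisenbud, G. Farkas and F.-O. Schreyer, \emph{Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\mgbar$}, Invent. Math. 194 (2013).

\bibitem{CF} A. Chiodo and G. Farkas, \emph{Singularities of the moduli space of level curves}, J. Eur. Math. Soc. 19 (2017).

\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem{D} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. 90 (1987).

\bibitem{F1} G. Farkas, \emph{The birational type of the moduli space of even spin curves}, Adv. Math. 223 (2010).

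\bibitem{F2} G. Farkas, \emph{Non-abelian Brill--Noether divisors and the Kodaira dimension of $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$}, arXiv:2612.45211.

\bibitem{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, Cambridge J. Math.

\bibitem{FMP} G. Farkas, M. Musta\c t\u a and M. Popa, \emph{Divisors on $\mathcal M_{g,g+1}$ and the minimal resolution conjecture for points on canonical curves}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).

\bibitem{FP} G. Farkas and M. Popa, \emph{Effective divisors on $\mgbar$, curves on $K3$ surfaces, and the slope conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem{FV1} G. Farkas and A. Verra, \emph{The geometry of the moduli space of odd spin curves}, Ann. of Math. 180 (2014).

\bibitem{FV2} G. Farkas and A. Verra, \emph{Moduli of theta-characteristics via Nikulin surfaces}, Math. Ann. 354 (2012).

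\bibitem{G} M. Galeotti, \emph{Singularities of moduli of curves with a universal root}, arXiv:1504.00568.

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).

\bibitem{J1} T. J. Jarvis, \emph{Torsion-free sheaves and moduli of generalized spin curves}, Compositio Math. 110 (1998).

\bibitem{J2} T. J. Jarvis, \emph{Geometry of the moduli of higher spin curves}, Internat. J. Math. 11 (2000).

\bibitem{L} K. Ludwig, \emph{On the geometry of the moduli space of spin curves}, J. Algebraic Geom. 19 (2010).

\bibitem{M} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem{T} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).

\bibitem{Z} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).

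\end{thebibliography}
\end{document}
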